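\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Tr}{\operatorname{Tr}}
\numberwithin{equation}{section}

\begin{document}
\title{Septic surfaces with 101 nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $\mu(d)$ be the largest number of ordinary double points (\emph{nodes}) on a complex surface of degree $d$ in $\pp^3$ with no other singularities. Its value is known for $d\le 6$. In this paper we consider the first unknown case and prove that
\[\mu(7)\ge 101.\]
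More precisely, we construct an explicit septic whose singularities are $85$ nodes and one ordinary quadruple point. We then show that the quadruple point can be split into $16$ nodes while the other $85$ are preserved.

The values $\mu(3)=4$ and $\mu(4)=16$ are classical. The equality $\mu(5)=31$ is due to Togliatti \cite{To} and Beauville \cite{Be}, and $\mu(6)=65$ to Barth \cite{Ba} and Jaffe--Ruberman \cite{JR}. In degree $7$, Varchenko \cite{Va} proved $\mu(7)\le 104$ and Chmutov \cite{Ch} found a surface with $93$ nodes. To our knowledge the best published lower bound is $\mu(7)\ge 99$, obtained by Labs \cite{La} in 2004. He also found a septic with $100$ nodes in characteristic $5$.

Our starting point is the binary code of even sets of nodes introduced in \cite{Be}. For a septic with $101$ nodes this code has dimension at least $8$, and even sets correspond to symmetric determinantal equations (cf.\ \cite{Ca}). We therefore look for a septic with an even set of $52$ nodes, given as the discriminant of a cubic sixfold containing a $\pp^3$. The use of discriminants of cubics goes back to Togliatti and is developed for quintics and sextics in \cite{Ca+}. Our sixfold is a deformation of Goryunov's cubic \cite{Go}. It has several hyperplane sections of determinantal type, and these produce its nodes.

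Section~\ref{tools} contains the general tools. The sixfold is studied in Section~\ref{sixfold} and the septic in Section~\ref{septic}.

\medskip
\paragraph{\bf Notations and conventions}
We work over $\C$, except that some open conditions are verified by reduction modulo $251$ or $257$. In these reductions $i$ denotes a square root of $-3$, which is not a square modulo either prime. A bar denotes the conjugation $i\mapsto -i$, and $\Tr(a)=a+\bar a$. We write $\omega$ for a primitive cube root of $1$. A multiple point is \emph{ordinary} if its projectivized tangent cone is smooth. We identify quadratic forms with symmetric matrices. All computations are exact, and the data needed to repeat them are displayed.

\section{Cubics, discriminants and deformations}\label{tools}

The first two lemmas hold over any algebraically closed field of characteristic $\ne 2,3$. Let $Y=\{F=0\}\subset\pp^7$ be a cubic.

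\begin{lem}\label{curve}
Assume that on a hyperplane $H$ one has $F|_H=\det M+l_1l_2l_3$, where $M$ is a symmetric $3\times 3$ matrix of linear forms and the $l_j$ are linear forms. Assume that $M$ maps $\{l_1=l_2=0\}\subset H$ isomorphically onto a hyperplane in the space of symmetric matrices, and that this hyperplane defines a smooth conic in the plane of matrices of rank $1$. Let $\Gamma\subset H$ be the corresponding curve and let $Q$ be the derivative of $F$ in a direction transverse to $H$.

Then $\Gamma\cap\Sing Y$ is the zero set of $Q|_\Gamma$, and a simple zero at which $l_3\ne 0$ is a node of $Y$.
\end{lem}
\begin{proof}
The first claim holds because $F|_H$ is singular along $\Gamma$. Near a matrix of rank $1$, the determinant is a unit times $a_1a_3-a_2^2$, where the $a_j$ are local equations of the rank $1$ locus. By assumption $a_1,a_2,a_3,l_1,l_2$ cut out $\Gamma$ transversally in $H$. So, where $l_3\neq 0$, the Hessian of $F|_H$ has rank $5$ and its kernel is the tangent line of $\Gamma$. Hence the Hessian of $F$ at a zero of $Q|_\Gamma$ is nondegenerate exactly when the zero is simple.
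\end{proof}

Assume now that $Y$ contains a $3$-space $\Pi$ disjoint from $\Sing Y$. Choose coordinates $(\mathbf v,\mathbf u)$ with $\Pi=\{\mathbf u=0\}$ and write
\[F(\mathbf v,\tau\mathbf u)=\tau A_{\mathbf u}(\mathbf v,\tau).\]
Then $A_{\mathbf u}$ is a quadratic form in five variables, and its diagonal entries have degrees $1,1,1,1,3$ in $\mathbf u$. The \emph{discriminant} of $(Y,\Pi)$ is the septic $X=\{\det A_{\mathbf u}=0\}\subset\pp^3$. Let $Z\subset X$ be the scheme defined by the $4\times 4$ minors of $A$. If $Z$ is finite, then it has length $52$. Indeed, the resolution of \cite{Jo} shows that the length depends only on the degrees of the entries. It equals $(e_1e_2-e_3)/2$, where the $e_j$ are the elementary symmetric functions of $1,1,1,1,3$ (see \cite{HT}).

\begin{lem}\label{disc}
Consider the projection $Y\setminus\Pi\to\pp^3$.
\begin{itemize}
\item[(i)] A reduced isolated point of $Z$ is a node of $X$, and no singular point of $Y$ lies over it.
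\item[(ii)] The singular points of $Y$ not lying over $Z$ map bijectively onto $\Sing X\setminus Z$, and nodes correspond to nodes.
\end{itemize}
\end{lem}
\begin{proof}
The blow-up of $Y$ along $\Pi$ is the quadric bundle $\{A_{\mathbf u}(\mathbf v,\tau)=0\}$. It has the same singularities as $Y$. Near a reduced isolated point of $Z$, the form $A$ is equivalent to $t_1^2+t_2^2+t_3^2+a_1t_4^2+2a_2t_4t_5+a_3t_5^2$, where $a_1,a_2,a_3$ are local coordinates on $\pp^3$. This gives (i). Near a point of $X\setminus Z$ it is equivalent to $t_1^2+\dots+t_4^2+ft_5^2$, where $f$ is a local equation of $X$. This gives (ii).
\end{proof}

We return to $\C$. The nodes of a nodal septic impose independent conditions on septics (\cite{Di}, see also \cite{Kl}). We need the following extension.

\begin{lem}\label{indep}
Let $X=\{f=0\}$ be a septic whose singularities are an ordinary quadruple point $P_0$ and nodes $P_1,\dots,P_\nu$. Then the map
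\[H^0(\OO_{\pp^3}(7))\to\OO_{\pp^3,P_0}/\mm_0^4\oplus\C^\nu,\]
given by the $3$-jet at $P_0$ and the values at the nodes, is surjective.
\end{lem}
\begin{proof}
Let $\pi\colon B\to\pp^3$ be the blow-up of $\Sigma=\{P_0,\dots,P_\nu\}$, with exceptional divisors $E_0,\dots,E_\nu$. Put $E=E_1+\dots+E_\nu$ and let $H$ be the pull-back of a plane. The strict transform of $X$ is $\tilde X\equiv 7H-4E_0-2E$. The divisor $D=\tilde X+E_0+E$ has simple normal crossings and affine complement. For $L=3H-E_0$ we have
\[7L\equiv 3\tilde X+5E_0+6E,\qquad K_B+D-L\equiv E.\]
The coefficients $3,5,6$ lie strictly between $0$ and $7$. Under these hypotheses the theorem of Esnault and Viehweg \cite[Theorem 6.2]{EV} says that $H^b(\Omega^a_B(\log D)\otimes L^{-1})=0$ for $a+b\ne 3$. Taking $a=b=2$, we get $H^2(T_B(-\log D)(E))=0$.

For $j\ge 1$ let $C_j$ be the conic $\tilde X\cap E_j$. The restriction of $T_B(-\log D)(E)$ to $E_j\cong\pp^2$ is an extension of $T_{\pp^2}(-\log C_j)(-1)$ by $\OO(-1)$. The first of these sheaves is the kernel of the surjection $T_{\pp^2}(-1)\to\OO_{C_j}(1)$, which is bijective on global sections. So the restriction has $H^1=0$, and it follows that $H^2(T_B(-\log D))=0$. By the exact sequence
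\[0\to T_B(-\log D)\to T_B(-\log(E_0+E))\to\OO_{\tilde X}(\tilde X)\to 0,\]
the last map is surjective on $H^1$.

The middle term is $\pi^*T_{\pp^3}(-E_0-E)$, so its $H^1$ is a quotient of $\bigoplus_j T_{P_j}\pp^3$. The group $H^1(\OO_{\tilde X}(\tilde X))$ is the cokernel of
\[H^0(\OO_{\pp^3}(7))\to\OO/\mm_0^4\oplus\bigoplus_{j\ge 1}\OO/\mm_j^2,\]
and a tangent vector at $P_j$ is sent to the corresponding derivative of $f$ in the $j$-th summand. For $j\ge 1$ these derivatives lie in $\mm_j$. Hence the cokernel of the map in the statement is spanned by the $3$-jets at $P_0$ of the partial derivatives of $f$. In affine coordinates, each partial derivative is a polynomial of degree $\le 7$ vanishing at all the nodes. So the cokernel is zero.
\end{proof}

The next proof uses the rescaling argument familiar from patchworking (cf.\ \cite{Sh}). The case $\nu=0$ is due to Ciliberto and Galati \cite{CG}.

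\begin{prop}\label{glue}
A septic as in Lemma \ref{indep} is a limit of septics with exactly $\nu+16$ nodes and no other singularities.
\end{prop}
\begin{proof}
In affine coordinates $x=(x_1,x_2,x_3)$ centred at $P_0$, write $f=f_4+\dots+f_7$. The plane quartic $f_4=0$ is smooth. By Hesse's theorem it is the discriminant of a net of quadrics in $\pp^3$ with eight base points, no four of them coplanar (\cite[\S 6.3]{Do}). The discriminant of the web of quadrics through six of these points is a Kummer quartic, whose singularities are $16$ nodes (see \cite{Hu}). So there is a polynomial $k_0$ of degree $\le 3$ such that $f_4+k_0=0$ has exactly $16$ singular points in $\C^3$, all nodes.

These nodes impose independent conditions on cubics. In fact, on the minimal resolution, which is a K3 surface, the polar cubics define a base point free system of self-intersection $36-32=4$. Its line bundle has $h^0=4$, so the cubics through the nodes form a space of dimension at most $4=20-16$.

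By Lemma \ref{indep}, the septic polynomials close to $f$ with a node near each of $P_1,\dots,P_\nu$ form a manifold, and the $3$-jet at the origin is a submersion on this manifold. Choose a local holomorphic section $j\mapsto f^{j}$ with $f^0=f$. For $k$ of degree $\le 3$ close to $k_0$ and for small $t$, put
\[j(x)=t^4k(x/t),\qquad G_{t,k}(x)=t^{-4}f^{j}(tx).\]
Then $G_{t,k}$ is holomorphic in $(t,k)$ and $G_{0,k}=f_4+k$. Near the $16$ nodes it has $16$ nondegenerate critical points. At $(0,k_0)$ the map sending $k$ to the $16$ critical values is a submersion. By the implicit function theorem there is $k(t)$, with $k(0)=k_0$, for which all these values vanish. For $t\ne 0$ the corresponding septic $f^j$ has $16$ nodes near $P_0$.

Finally, $f^j$ has $27$ critical points near $P_0$, counted with multiplicity, and $f_4+k_0$ has $27$ in $\C^3$. So after rescaling all the former converge to the latter. Those that do not converge to one of the $16$ nodes have nonzero critical value. Hence there are no further singular points.
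\end{proof}

\section{A cubic sixfold with many nodes}\label{sixfold}

We first describe a family of cubics with two parameters $p,q$. Put
\begin{gather*}
e=1+p+q,\qquad g=1+2p+2q+pq,\qquad n=(1-p)(1-q),\\
\delta=q-p,\qquad k=p^2+pq+q^2,\qquad H_1=q-p^2,\qquad H_2=p-q^2,\\
J_1=1-3pq+2p^3,\qquad J_2=1-3pq+2q^3,
\end{gather*}
and assume $e\neq 0$. Write $\C^8=W_0\oplus W_1\oplus W_2$, with coordinates $(d_0,r_0,y_0,x)$ on $W_0$ and $(r_j,s_j)$ on $W_j$ for $j=1,2$. Define linear forms
\begin{gather*}
y_1=s_1+pr_1,\qquad y_2=s_2+qr_2,\qquad d_j=-3H_jy_j-J_jr_j\quad(j=1,2),\\
\ell=g(n^2+3\delta^2)d_0+2r_0+3(1-pq)y_0,\qquad \lambda=g^3d_0+2r_0-3gy_0,
\end{gather*}
and matrices
\[
M=\begin{pmatrix}d_0&r_2&r_1\\ r_2&d_1&r_0\\ r_1&r_0&d_2\end{pmatrix},\qquad
N=\begin{pmatrix}0&-e&-e\\ -e&g^2&-gk\\ -e&-gk&g^2\end{pmatrix}.
\]
Let $Y\subset\pp^7$ be defined by
\begin{equation}\label{F}
F=\det M+y_0^3+y_1^3+y_2^3-3y_0y_1y_2+x(r_1r_2-s_1s_2)+\frac{x(x+\ell)\lambda}{72e^2}.
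\end{equation}
Grouping the terms, we get
\begin{equation}\label{split}
F=C(s_1,r_1)+C(r_2,s_2)+T+F_0,
\end{equation}
where
\begin{align*}
C(s,r)&=s^3+3ps^2r+3qsr^2+r^3,\\
T&=d_0d_1d_2+2r_0r_1r_2-3y_0y_1y_2+x(r_1r_2-s_1s_2),\\
F_0&=y_0^3-d_0r_0^2+x(x+\ell)\lambda/(72e^2).
\end{align*}
Here $T$ is trilinear on $W_0\times W_1\times W_2$.

The form $F$ has two symmetries. The first is the map $\varphi$ of order $3$ that acts on $W_j$ by $\omega^j$. The second is the involution
\[\iota\colon\quad r_1\leftrightarrow s_2,\qquad s_1\leftrightarrow r_2,\qquad x\mapsto -x-\ell,\]
which fixes $d_0,r_0,y_0$. It preserves $T$ because the coefficient of $r_1r_2$ in $T$ exceeds that of $s_1s_2$ by $2x+\ell$.

Two hyperplane sections have the form required in Lemma \ref{curve}. On $x=0$ we have
\begin{equation}\label{first}
F=\det M+\prod_{j=0}^2(y_0+\omega^jy_1+\omega^{2j}y_2).
\end{equation}
On $y_0+y_1+y_2=x/6$ we have, with $h=x/(6e^2)$,
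\begin{equation}\label{second}
F=\det(M+hN)+\tfrac1{12}\,h\,(b_+^2+3b_-^2),
\end{equation}
where
\begin{align*}
b_+&=ng^2d_0+2r_0-3(p+q+pq)y_0-x/2+6e(r_1+r_2),\\
b_-&=\delta\bigl(g^2d_0-x/6+2e(r_1+r_2)\bigr)+3e(y_1-y_2)-2k(r_1-r_2).
\end{align*}
This is an identity in $p,q$, checked by expanding both sides.

\begin{remark}
For $p=q=0$, the cubic $Y$ is isomorphic to the $56$-nodal cubic of \cite{Go}, given in $\pp^8$ by $2x_0+\sum_1^8x_j=2x_0^3+\sum_1^8x_j^3=0$. This is not needed in the proofs.
\end{remark}

We now fix $p$ and $q$ for the rest of the paper. Let $\theta$ be a root of
\begin{equation}\label{quintic}
\theta^5-10\theta^4+16\theta^3-5\theta^2-4\theta+1=0.
\end{equation}
This polynomial is irreducible, since it is so modulo $2$. Put
\[
\Delta=\theta^2-7\theta+1,\qquad \alpha=\frac{(\theta+1)(\theta-2)}{\Delta},\qquad
\beta=\frac{3(2\theta-1)^2}{(\theta+1)(\theta-2)^2}-1.
\]
Let $\rho_3$ be a root of $(1+\rho)^2=\alpha\beta^2\rho$, and set
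\[
\rho_2=\frac{\beta}{1+\rho_3},\qquad \rho_1=\alpha\rho_2,\qquad
p=\frac13\sum_j\rho_j,\qquad q=\frac13\sum_j\rho_j^{-1}.
\]
Then $\rho_1\rho_2\rho_3=1$ and $C(s,r)=\prod_j(s+\rho_jr)$. The field $\Q(\theta,\rho_3)$ has degree $10$. We use two of its primes, with residue fields $\F_{257}(i)$ and $\F_{251}(i)$:
\[
\begin{array}{c|ccccccc}
 &\theta&\alpha&\beta&\rho_1&\rho_2&\rho_3&p\\ \hline
257&171&41&177&159-53i&217+99i&129+129i&-3+144i\\
251&14&230&91&174+106i&171+234i&20+143i&38+161i
\end{array}
\]
In both cases $q$ reduces to $\bar p$. The $\rho_j$ are distinct, so by \eqref{split} no singular point of $Y$ lies on $\pp(W_1)$ or $\pp(W_2)$. We single out the vectors
\[V=(g^{-2},g,1,6)\in W_0,\qquad V^*=\iota(V).\]

\begin{thm}\label{fifty}
The singular locus of $Y$ is finite. It contains $50$ nodes, namely $V$, $V^*$ and $16$ orbits of $\varphi$ of length $3$.
\end{thm}
\begin{proof}
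We apply Lemma \ref{curve} twice. Its hypotheses are open conditions and simple zeros lift to characteristic $0$, so we may compute modulo $257$. There
\[e=-5,\quad g=12,\quad H_1=\bar H_2=2-51i,\quad J_1=\bar J_2=130-111i.\]
We write a matrix of rank $1$ as $\mathbf m\mathbf m^t$, with $\mathbf m=(m_0,\,m_1+im_2,\,m_1-im_2)^t$.

Consider first \eqref{first}. Since $H_1H_2\ne 0$, the entries of $M$ and $y_0$ are coordinates on $x=0$. Let $\Gamma_1$ be the curve $x=0$, $y_0=y_1=y_2$, $M=\mathbf m\mathbf m^t$. It corresponds to the smooth conic
\[51m_1^2+4m_1m_2+104m_2^2-m_0(17m_1+24m_2)=0,\]
parametrized by $(m_0,m_1,m_2)=(104t^2+4t+51,\ 24t+17,\ 24t^2+17t)$. Substitution gives
\begin{align*}
\partial F/\partial x&=108\,\chi(t)\,(t-29)(t-67)(t-82)(t-140)(t-168),\\
\ell&=36\,\chi(t)\,(t+3),\\
y_0&=171\,(24t+17)(124t^3+29t^2+133t+111),
\end{align*}
where $\chi(t)=(t+6)(t+36)(t-45)$. The eight zeros of $\partial F/\partial x$ are simple and $y_0$ vanishes at none of them. So $\Gamma_1\cap\Sing Y$ consists of $8$ nodes, and $\ell\neq 0$ at five of them. The curves $\varphi^j(\Gamma_1)$ meet only where $y_0=0$. Thus we get $24$ nodes with $x=0$. Applying $\iota$, we get $15$ more with $x\ne 0$ and $x+\ell=0$. These $39$ nodes form $13$ orbits of length $3$.

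Consider next \eqref{second}. Let $\Gamma_2$ be the curve in that hyperplane defined by $b_+=b_-=0$ and $M+hN=\mathbf m\mathbf m^t$. The equation $b_-=0$ determines $h$ in terms of the entries of $M+hN$:
\[h=44m_0^2+85m_0m_1+170m_0m_2-102m_1^2-8m_1m_2+49m_2^2.\]
Then $b_+=0$ becomes the smooth conic
\[4m_0^2+58m_0m_1+19m_0m_2+25m_1^2+114m_1m_2-63m_2^2=0,\]
parametrized by $(-51t^2-114t+46,\ 4t^2+19t-63,\ -44t+112)$. With $\psi(t)=t^3+39t^2-58t+81$, substitution gives
\begin{align*}
\partial F/\partial y_0&=85\,\psi(t)\,(t-96)(t-59)(t+59)(t-51)(t+44),\\
x&=-11t^4-43t^3+30t^2-28t+81,\\
x+\ell&=-32\,\psi(t)\,(t-140).
\end{align*}
The zeros $t=96,\ 59,\ 51,\ -44$ are simple and have $x\ne 0$, so they give nodes. At these nodes the $\varphi$-invariant function $(x+\ell)/x$ takes the values $47,\ 76,\ 186,\ -1$. The first node is $V$: this is a singular point of $Y$, and it lies on $\Gamma_2$ with $\mathbf m=(-e/g,g,g)^t$ and $h=1$. At $V^*$ the function takes the value $1/47\ne 47$. The other three nodes are not in $\pp(W_0)$, because $m_2\neq 0$, so they give three more orbits of length $3$. Altogether we have $39+2+9=50$ nodes.

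It remains to prove that $\Sing Y$ is finite. A component of positive dimension would meet $x=0$. So it is enough to show that a singular point of $Y$ with $x=0$ lies on one of the curves $\varphi^j(\Gamma_1)$, for then it is a node.

At such a point $\partial F/\partial y_0=0$, so we can write $(y_0,y_1,y_2)=(t_1t_2,t_1^2,t_2^2)$. Let $\Lambda$ be the symmetric matrix of $t_1y_1-t_2y_2$, regarded as a linear form in $M$. Differentiating \eqref{first} with respect to the entries of $M$ gives
\[\operatorname{adj}M=-3(t_1^3-t_2^3)\Lambda.\]
If $t_1^3=t_2^3$, then $M$ has rank $1$ and the point lies on one of the three curves. Otherwise $\det M=-(t_1^3-t_2^3)^2\ne 0$, and $M$ is a nonzero multiple of $\operatorname{adj}\Lambda$. Evaluating $y_1$ and $y_2$ at $\operatorname{adj}\Lambda$, we find
\[(t_1^2:t_2^2)=(J_1^2H_1^{-3}t_1^2:J_2^2H_2^{-3}t_2^2).\]
Modulo $257$ one has $J_1^2H_2^3\ne J_2^2H_1^3$, hence $t_1t_2=0$. But then the point lies on $\pp(W_1)$ or $\pp(W_2)$, which is impossible.
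\end{proof}

\section{An application to septic surfaces}\label{septic}

The parameters were chosen so that $Y$ contains a $3$-space in special position. Put
\[
c=-\tfrac12(p-\rho_1)(q-\rho_2^{-1}),\qquad c'=-\tfrac12(p-\rho_2)(q-\rho_1^{-1}).
\]
Define $\xi_0\in W_1$, $\eta_0\in W_2$ and $P,P'\in W_0$ by
\begin{gather*}
\xi_0=\frac{(1,-\rho_1)}{p-\rho_1},\qquad \eta_0=\frac{(1,-\rho_2^{-1})}{q-\rho_2^{-1}},\\
P=(c^{-2},c,1,0),\qquad P'=\iota(c'^{-2},c',1,0).
\end{gather*}
Let $\Pi\subset\pp^7$ be the span of these four vectors.

\begin{lem}\label{space}
One has, identically in $v,v',a,b,w$,
\[
F(v\xi_0+v'\eta_0+aP+bP'+wV)=\frac{27}4(1-2\theta)^2\,w\Bigl(\frac a{2-\theta}-\frac b{1+\theta}\Bigr)^2.
\]
In particular $\Pi\subset Y$.
\end{lem}
\begin{proof}
Put $\sigma=-9(2\theta-1)^2/\bigl((\theta+1)(\theta-2)^3\Delta\bigr)$. From the definitions and \eqref{quintic} one obtains the following equalities in $\Q(\theta)$:
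\begin{gather*}
c=(1-\theta)\sigma,\quad c'=\theta\sigma,\quad g=2\theta(1-\theta)\sigma,\quad e=\tfrac13(1+\theta)(1-2\theta)\sigma,\\
\ell(P)=\frac{2(2-\theta)(1+\theta)^3\sigma}{3(1-\theta)^2},\qquad
\ell(P')=-\frac{2\Delta(2-\theta)^2\sigma}{3\theta^2}.
\end{gather*}
We substitute them in \eqref{split}, using \eqref{quintic} in the form
\[\theta^2(2-\theta)^3=(1-\theta^2)(1-2\theta)^2.\]
The two binary cubics vanish at $\xi_0$ and $\eta_0$. The linear form
\[T(\,\cdot\,,\xi_0,\eta_0)=4c^2d_0-\frac{r_0}c-3y_0+\frac{\alpha-1}{2c}\,x\]
vanishes at $P$, $P'$ and $V$. So only $F_0(aP+bP'+wV)$ is left. Since $\lambda(t^{-2},t,1)=(g-t)^2(g+2t)/t^2$, it expands to the expression in the statement.
\end{proof}

\begin{thm}\label{quadruple}
The space $\Pi$ is disjoint from $\Sing Y$. The singularities of the discriminant $X$ of $(Y,\Pi)$ are one ordinary quadruple point and $85$ nodes.
\end{thm}
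\begin{proof}
In this proof we reduce modulo $251$. There
\begin{gather*}
P=(17,145,1,0),\qquad P'=(144,230,1,209),\\
V=(122,44,1,6),\qquad V^*=(122,44,1,140),\\
\xi_0=\bar\eta_0=(203+143i,\ 112+35i).
\end{gather*}
Choose $\xi_1\in W_1$ and $\eta_1\in W_2$ reducing to $(52+72i,\ 236+197i)$ and to its conjugate. Write a vector of $\C^8$ as
\[
v\xi_0+\bar v\eta_0+aP+b\Bigl(P'+\frac{2-\theta}{1+\theta}P\Bigr)+u\xi_1+\bar u\eta_1+zV^*+wV.
\]
Here $v,\bar v,u,\bar u$ are independent variables, and we extend the bar to them in the obvious way. The coordinates on $\pp^3$ are $(u:\bar u:z:w)$, and $\varphi$ acts on them by $(\omega,\omega^2,1,1)$. The reduction of $F$ is
\begin{equation}\label{red}
\begin{split}
&\Tr\bigl(uv^2+u\bar vS+(220+149i)u^3\bigr)+u\bar u(21a+104b+62z+96w)\\
&\quad+z(66v\bar v+59a^2+63ab+111b^2)+93wa^2+zw(106a+49b),
\end{split}
\end{equation}
where
\[S=(227+230i)a+(155+2i)b+(81+99i)z+(235+179i)w.\]
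The form $A$ is obtained by multiplying $u,\bar u,z,w$ by $\tau$ and dividing by $\tau$. We write $S_\tau$ for $S$ with $z,w$ replaced by $\tau z,\tau w$.

\smallskip
\emph{Step 1: $Y$ is smooth along $\Pi$.} A singular point of \eqref{red} on $\Pi$ satisfies
\[a=v^2+(155+2i)\bar vb=\bar v^2+(155-2i)vb=66v\bar v+111b^2=0.\]
If $v\bar v=0$, all the coordinates vanish. Otherwise $v\bar v=192b^2$, and this is impossible since $66\cdot192+111\ne 0$.

\smallskip
\emph{Step 2: the point $O=(0:0:0:1)$ is an ordinary quadruple point of $X$.} By Lemma \ref{space}, the form $A_O$ is a nonzero multiple of $a^2$ already in characteristic $0$. So near $O$ the form $A$ is the sum of a nondegenerate form of rank $1$ and a $4\times 4$ block vanishing at $O$. Hence $X$ has multiplicity $\ge 4$ at $O$. Moreover the ideal of $Z$ is contained in $\mm_O^3$, so $Z$ has length $\ge 10$ at $O$. The linear part of the block reduces to
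\[\Tr\bigl(uv^2+u\bar v((155+2i)b+(235+179i)\tau)\bigr)+z(66v\bar v+111b^2+49b\tau).\]
Its determinant is a nonzero multiple of
\[(u\bar u)^2-39z^2u\bar u+185z^4+z\Tr\bigl((82+95i)u^3\bigr).\]
This plane quartic has no singular point with $zu\bar u=0$. At any other singular point, $t=u\bar u/z^2$ would satisfy
\[t^2+39t-53=4t^2-135t+15=0,\]
and these polynomials are coprime modulo $251$. So the quartic is smooth, modulo $251$ and therefore in characteristic $0$.

\smallskip
\emph{Step 3: the reduction of $Z$ is finite.} By Step 2, $O$ is an isolated point of it. So it suffices to show that it has no other point on the plane $\bar u=0$. If $\bar u=z=0$ and $u\ne 0$, then
\[A=uv^2+u\bar vS_\tau+93wa^2+(220+149i)u^3\tau^2\]
has rank $\ge 4$. If $\bar u=0$ and $z=1$, put $t=u^3/89$. Then $A$ is the sum of a hyperbolic plane and the ternary form
\[(59+93w)a^2+63ab+111b^2+w(106a+49b)\tau+t\bigl(S_\tau^2+(2+209i)\tau^2\bigr).\]
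Consider its minors with rows and columns $(ab\,|\,ab)$, $(ab\,|\,b\tau)$ and $(b\tau\,|\,b\tau)$. They are
\begin{gather*}
223+32w+t\bigl(56+137i+(62+181i)w\bigr),\\
97w+t\bigl(21+144i+(211+211i)w\bigr),\\
90w^2+t\bigl(111+233i+(15+142i)w+(111+199i)w^2\bigr)+(144+208i)t^2.
\end{gather*}
The vanishing of the first two gives
\[w^2-(47+44i)w+59+71i=0,\qquad t=-9-47i-(10+102i)w.\]
The third then equals $(81+152i)w+135+108i$. Its root $w=121+35i$ does not satisfy the quadratic equation. So $A$ has rank $\ge 4$ in this case too.

\smallskip
\emph{Step 4: $Z$ consists of $O$ and $42$ reduced points.} The reduction of $A$ has rank $3$ at the following $14$ points $(u:\bar u:1:w)$, where now $\bar u$ is the conjugate of $u$:
\[
\begin{array}{r|r@{\qquad\qquad}r|r}
u&w&u&w\\ \hline
236+173i&81&239+80i&167\\
225+125i&44&1+160i&50\\
42+62i&78&200+218i&182\\
18+242i&199&154+214i&26\\
214+30i&38&197+129i&27\\
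150+58i&16&131+9i&43\\
112+101i&11&171+107i&96
\end{array}
\]
The values of $w$ are distinct and $u\ne 0$, so the $\varphi$-orbits of these points give $42$ distinct points. The reduction of $Z$ has length $52$, of which at least $10$ is at $O$. Hence the $42$ points are reduced and there are no others apart from $O$.

Now regard $Z$ as a scheme over the local ring of our prime. It is proper with finite special fibre, hence finite. Both fibres have length $52$, so it is flat. Thus the $42$ points lift to $42$ reduced points in characteristic $0$, and by Step 2 the remaining length is at $O$. By Lemma \ref{disc} these $42$ points are nodes of $X$.

\smallskip
\emph{Step 5: $X$ has at least $43$ nodes outside $Z$.} The singular points of $Y$ over $O$ form the intersection of three quadrics in the $3$-space $\pp(\ker A_O)$, namely the coefficients of $u,\bar u,z$ in the linear part of the block of Step 2. By Theorem \ref{fifty} this intersection is finite, so it has at most $8$ points. It is $\varphi$-invariant, and it contains $V$ but not $V^*$. Therefore it contains at most $7$ of the $50$ nodes of Theorem \ref{fifty}. By Step 4 and Lemma \ref{disc}, the others map to distinct nodes of $X$ outside $Z$. We have now found a $\varphi$-invariant set of at least $85$ nodes of $X$.

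\smallskip
\emph{Step 6: there are no other singular points.} By Theorem \ref{fifty} and Lemma \ref{disc}, $X$ has isolated singularities. We use the spectrum, normalized to be symmetric about $3/2$. Varchenko's bound \cite{Va} says that in any open interval of length $1$ the singular points of $X$ together have at most as many spectral numbers as $x_1^7+x_2^7+x_3^7$. The spectrum of an ordinary $m$-fold point consists of the numbers $(k_1+k_2+k_3)/m$ with $0<k_j<m$.

For the interval $(4/7,11/7)$ the bound is $6+10+15+21+25+27=104$, and $O$ contributes $1+3+6+7=17$. Every other singular point contributes at least $1$. Indeed, it deforms to a node, so by semicontinuity \cite{St} it has a spectral number in $(1,2]$, and by symmetry it has one in $[1,3/2]$.

Since $17+85=102$, Step 5 gave exactly $85$ nodes, and $X$ has at most two further singular points. Such a point is fixed by $\varphi$ and is not in $Z$. So it is the image of a $\varphi$-fixed singular point of $Y$, which must lie in $\pp(W_0)$. Hence it lies on the line $u=\bar u=0$. By \eqref{red} this line is not contained in $X$. It meets $X$ with multiplicity $\ge 4$ at $O$ and $\ge 2$ at the image of $V^*$, so it contains no third singular point.
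\end{proof}

\begin{thm}\label{main}
There is a surface of degree $7$ in $\pp^3_\C$ with exactly $101$ nodes and no other singularities. In particular $\mu(7)\ge 101$.
\end{thm}
\begin{proof}
Apply Proposition \ref{glue}, with $\nu=85$, to the surface of Theorem \ref{quadruple}.
\end{proof}

\begin{remark}
The nodes of a nodal septic can be smoothed independently (\cite{Di}, \cite{Kl}). So every number of nodes from $0$ to $101$ occurs, and the surfaces of Theorem \ref{main} depend on $104-101=3$ moduli. We do not know whether a septic with $102$ nodes exists.
\end{remark}

\begin{thebibliography}{Ca+}
\bibitem[Ba]{Ba} W. Barth, \emph{Two projective surfaces with many nodes, admitting the symmetries of the icosahedron}, J. Algebraic Geom. 5 (1996), 173--186.
\bibitem[Be]{Be} A. Beauville, \emph{Sur le nombre maximum de points doubles d'une surface dans $\pp^3$ ($\mu(5)=31$)}, in: Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers 1979, Sijthoff \& Noordhoff, 1980, 207--215.
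\bibitem[Ca]{Ca} F. Catanese, \emph{Babbage's conjecture, contact of surfaces, symmetric determinantal varieties and applications}, Invent. Math. 63 (1981), 433--465.
\bibitem[Ca+]{Ca+} F. Catanese et al., \emph{Varieties of nodal surfaces, coding theory and discriminants of cubic hypersurfaces}, arXiv:2206.05492.
\bibitem[Ch]{Ch} S. V. Chmutov, \emph{Examples of projective surfaces with many singularities}, J. Algebraic Geom. 1 (1992), 191--196.
\bibitem[CG]{CG} C. Ciliberto, C. Galati, \emph{On nodal deformations of singular surfaces in $\pp^3$}, arXiv:2602.09177.
\bibitem[Di]{Di} A. Dimca, \emph{On the syzygies and Hodge theory of nodal hypersurfaces}, Ann. Univ. Ferrara 63 (2017), 87--101.
\bibitem[Do]{Do} I. Dolgachev, \emph{Classical algebraic geometry: a modern view}, Cambridge Univ. Press, 2012.
\bibitem[EV]{EV} H. Esnault, E. Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20, Birkh\"auser, 1992.
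\bibitem[Go]{Go} V. V. Goryunov, \emph{Symmetric quartics with many nodes}, Adv. Soviet Math. 21 (1994), 147--161.
\bibitem[HT]{HT} J. Harris, L. Tu, \emph{On symmetric and skew-symmetric determinantal varieties}, Topology 23 (1984), 71--84.
\bibitem[Hu]{Hu} R. W. H. T. Hudson, \emph{Kummer's quartic surface}, Cambridge Univ. Press, 1905.
\bibitem[JR]{JR} D. Jaffe, D. Ruberman, \emph{A sextic surface cannot have 66 nodes}, J. Algebraic Geom. 6 (1997), 151--168.
\bibitem[Jo]{Jo} T. J\'ozefiak, \emph{Ideals generated by minors of a symmetric matrix}, Comment. Math. Helv. 53 (1978), 595--607.
\bibitem[Kl]{Kl} R. Kloosterman, \emph{Nodal surfaces with obstructed deformations}, arXiv:1612.06726.
\bibitem[La]{La} O. Labs, \emph{A septic with 99 real nodes}, Rend. Sem. Mat. Univ. Padova 116 (2006), 299--313; arXiv:math/0409348.
\bibitem[Sh]{Sh} E. Shustin, \emph{Gluing of singular and critical points}, Topology 37 (1998), 195--217.
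\bibitem[St]{St} J. H. M. Steenbrink, \emph{Semicontinuity of the singularity spectrum}, Invent. Math. 79 (1985), 557--565.
\bibitem[To]{To} E. G. Togliatti, \emph{Una notevole superficie di $5^o$ ordine con soli punti doppi isolati}, Vierteljschr. Naturforsch. Ges. Z\"urich 85 (1940), 127--132.
\bibitem[Va]{Va} A. N. Varchenko, \emph{On the semicontinuity of the spectrum and an upper bound for the number of singular points of a projective hypersurface}, Soviet Math. Dokl. 27 (1983), 735--739.
\end{thebibliography}

\end{document}
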